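# Regularity forces symmetry: Wilbrink's conditions for unitals, and finite quadrangles with regular lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilbrink characterized the Hermitian unitals in 1983 by three conditions, and showed that the third is redundant for even order. We prove that it is redundant for every order. We also prove that a finite thick generalized quadrangle in which every line is regular is $Q(4,q)$ or $Q(5,q)$. Both results come from one construction, which produces a doubly transitive group from a single regulus of regular lines.

## 1. Introduction

### Unitals

A *unital* of order $q\ge2$ is a $2$-$(q^3+1,q+1,1)$ design. Two blocks $K,K'$ missing a point $x$ are *$x$-parallel*, written $K\parallel_xK'$, if they meet the same blocks through $x$. Wilbrink [16] introduced the following conditions.

- **(I)** There is no O'Nan configuration, that is, no four blocks meeting pairwise in six distinct points.
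- **(II)** If $x\notin K$, $y\ne x$, and the block $xy$ meets $K$, then some block through $y$ is $x$-parallel to $K$.
- **(III)** Let $B_1,B_2,B_3$ be distinct blocks through $x$, and let $y_m,z_m\in B_m\setminus\{x\}$. If $y_1y_2\parallel_xz_1z_2$ and $y_1y_3\parallel_xz_1z_3$, then $y_2y_3\parallel_xz_2z_3$.

He proved that a unital is Hermitian if and only if it satisfies all three, and that (I) and (II) imply (III) when $q$ is even. Hui [4] later gave a geometric proof of the even case, which uses Dembowski's theorem on inversive planes of even order. To my knowledge the odd case has remained open.

**Theorem A.** *A unital of any order is Hermitian if and only if it satisfies* (I) *and* (II).

Piper's conjecture [7] that (I) alone suffices is not proved here.

### Generalized quadrangles

Our generalized quadrangles are finite, of order $(s,t)$ with $s,t\ge2$. See [6] for background. Two disjoint lines have $s+1$ transversals. The pair is *regular* if there are $s+1$ lines meeting all these transversals. Those lines form a *regulus*, and together with the transversals they form a *grid* with $(s+1)^2$ points. A line is *regular* if it forms a regular pair with every line disjoint from it. Regular points are defined dually.

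All lines of the quadrics $Q(4,q)$ and $Q(5,q)$ are regular. The converse for $s=t$ is Benson's theorem of 1970 ([1]; see [6, 5.2.1]). For $s\ne t$ it was known, to my knowledge, only under extra hypotheses:

- J. A. Thas assumed the existence of many subquadrangles [6, 5.3.5].
- J. A. Thas and Van Maldeghem [13] assumed Veblen's axiom in the associated dual nets.
- Recent work of J. A. Thas [11, 12] on regular lines assumes a translation quadrangle.

**Theorem B.** *A finite thick generalized quadrangle in which every line is regular is isomorphic to $Q(4,q)$ or $Q(5,q)$. Dually, one in which every point is regular is isomorphic to $W(q)$ or $H(3,q^2)$.*

This follows from a local theorem.

**Theorem C.** *Suppose that a generalized quadrangle $\mathcal S$ of order $(s,t)$ has a regulus all of whose lines are regular. Then $s=q$ is a prime power, and one of the following holds.*

1. *$t=q$ and $\mathcal S\cong Q(4,q)$.*
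2. *$t=q^2$, and the grid of the regulus lies in $q+1$ subquadrangles isomorphic to $Q(4,q)$, which together contain every line meeting the grid.*

This conclusion was known when the lines of the regulus are *axes of symmetry*, by work of Kantor [5] and K. Thas [14, 15] on span-symmetric quadrangles. Theorem C assumes no automorphisms. Nonclassical span-symmetric quadrangles of order $(q,q^2)$ exist [15], so case 2 cannot be strengthened to $\mathcal S\cong Q(5,q)$.

### The method

The starting idea is due to Struyve and Van Maldeghem [10, §§5–6]. Regularity gives canonical maps between local parts of a quadrangle. One composes these maps, proves that the result is independent of the route taken, and obtains collineations. In their construction of symmetries, independence of the route comes from an assumed little Desargues axiom.

They apply this to infinite quadrangles of mixed type. Unitals do not appear there. The question answered by Theorem B is mentioned as background but not treated.

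The new observation here is that along a regulus of regular lines no Desargues axiom is needed (Lemma 2 and Proposition 3). Section 2 proves this. Sections 3 and 4 are independent of each other.

## 2. Symmetries from a regulus of regular lines

Let $\mathcal S$ have order $(s,t)$. Fix a grid with lines $L_i$ $(i\in I)$ and $M_a$ $(a\in A)$, where $|I|=|A|=s+1$, and with points $z_{ia}=L_i\cap M_a$. **Assume that every $L_i$ is regular.**

Let $\Omega$ be the set of points off the grid, and let $F_{ia}$ be the set of lines through $z_{ia}$ other than $L_i$ and $M_a$. Put $X_i=\bigcup_aF_{ia}$ and $X=\bigcup_iX_i$. The quadrangle axioms give the following facts.

- A line of $X$ contains one grid point and $s$ points of $\Omega$.
- Each $\omega\in\Omega$ lies on exactly one line $\omega_i\in X_i$. Define $g_\omega:I\to A$ by $\omega_i\in F_{i,g_\omega(i)}$. This is a bijection, since $\omega$ is collinear with exactly one point of each $M_a$.
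- Call distinct lines of $X$ *adjacent* if they meet in $\Omega$. A line of $F_{ia}$ is adjacent to exactly one line of $F_{jb}$ if $i\ne j$ and $a\ne b$, and to none otherwise.

There are no triangles in $\mathcal S$. So the maximal cliques of the adjacency graph are the sets $\{\omega_i:i\in I\}$, and they correspond bijectively to the points of $\Omega$.

A *walk* in $I$ or $A$ is a finite sequence in which consecutive terms are distinct. Let $\gamma=(i_0,\dots,i_n)$ and $\eta=(a_0,\dots,a_n)$ be walks of the same length. For $u\in F_{i_0a_0}$ there is a unique sequence $u=u_0,\dots,u_n$ of successively adjacent lines with $u_m\in F_{i_ma_m}$. Write
$$u[\gamma,\eta]=u_n .$$
These maps act on the right. All other maps act on the left.

The lines through a point $\omega\in\Omega$ are mutually adjacent. Hence, for every walk $\gamma$ from $i$ to $k$,
$$\omega_i[\gamma,g_\omega\gamma]=\omega_k. \tag{1}$$

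**Lemma 1.** *Let $u\in F_{ia}$.*

(a) *The line $u[(i,j,k),(a,b,a)]$ does not depend on $b\ne a$.*

(b) *The line $u[(i,j,i),(a,b,c)]$ does not depend on $j\ne i$.*

*Proof.* (a) The lines $u$ and $L_j$ are disjoint. Their transversals are $M_a$ and the lines $v_b=u[(i,j),(a,b)]$ for $b\ne a$. Since $L_j$ is regular, $u$ and $L_j$ lie in a regulus. Let $u'$ be its line through $z_{ka}\in M_a$. Then $u'$ is disjoint from $L_j$, so it meets every $v_b$ in a point of $\Omega$. Thus $u'$ is the neighbour of $v_b$ in $F_{ka}$, for every $b$.

(b) Let $j,j'\neq i$, and put
$$v=u[(i,j),(a,b)],\qquad v'=u[(i,j'),(a,b)],\qquad w=v[(j,i),(b,c)].$$
By (a),
$$v'=v[(j,i,j'),(b,a,b)]=v[(j,i,j'),(b,c,b)]=w[(i,j'),(c,b)].$$
So $w$ is also the neighbour of $v'$ in $F_{ic}$. ∎

The *reduction* of a walk is obtained by replacing backtracks $(a,b,a)$ by $(a)$ until none remain. It is unique, and its length has the same parity as that of the walk.

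**Lemma 2.** *The map $[\gamma,\eta]$ depends only on the reduction of $\gamma$ and the reduction of $\eta$.*

*Proof.* By Lemma 1, we may change the middle term of a backtrack in either walk, leaving the other walk alone, without changing $[\gamma,\eta]$. Such a change turns $(c,a,b,a)$ into $(c,a,c,a)$, which moves the backtrack one step towards the start.

Repeating this turns $\eta$ into a number of copies of $(a_0,b_0,a_0)$ followed by its reduction, where $b_0\ne a_0$ is any fixed element. The same holds for $\gamma$. This proves the lemma for pairs of walks of a given length.

Two pairs with the same reductions differ in length by an even number. We equalize the lengths by prefixing copies of $((i_0,j_0,i_0),(a_0,b_0,a_0))$, which acts as the identity. ∎

We can therefore define $[\gamma,\eta]$ whenever the two lengths have the same *parity*, by padding the shorter walk with backtracks. When the endpoints match, we have
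$$[\gamma,\eta][\gamma',\eta']=[\gamma\gamma',\eta\eta'],\qquad [\gamma,\eta]^{-1}=[\gamma^{-1},\eta^{-1}].$$
Here $\gamma^{-1}$ is the reversed walk. We write $1$ for a walk of length zero.

Call a connected component of the point-line geometry $(\Omega,X)$ a *sheet*, and fix a sheet $(\Omega',X')$. Let $G$ be the group of automorphisms $\varphi$ of this sheet for which there is a permutation $\bar\varphi$ of $I$ with
$$\varphi(F_{ia}\cap X')=F_{\bar\varphi(i),a}\cap X'\qquad\text{for all }i,a.$$
For $\varphi\in G$ and $\omega\in\Omega'$ we have
$$g_{\varphi\omega}\circ\bar\varphi=g_\omega. \tag{2}$$
In particular $\bar\varphi$ is unique, and $G$ acts on $I$. Let $U_i\le G$ be the subgroup fixing every line of $X_i\cap X'$.

**Proposition 3.** *If $\omega,\omega'\in\Omega'$ lie on a line $u\in X_i$, then some $\varphi\in U_i$ maps $\omega$ to $\omega'$.*

*Proof.* Let $u\in F_{ia}$. Put $g=g_\omega$, $h=g_{\omega'}$ and $\alpha=h^{-1}g$. Since $g(i)=h(i)=a$, the permutation $\alpha$ fixes $i$.

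Let $\gamma$ be a closed walk at $i$, and let $\eta$ be any walk starting at $a$ whose length has the same parity. Applying (1) at $\omega$ gives
$$u[\gamma,\eta]=u[\gamma,g\gamma]\,[1,(g\gamma)^{-1}\eta]=u[1,(g\gamma)^{-1}\eta].$$
Applying (1) at $\omega'$ in the same way gives $u[\alpha\gamma,\eta]=u[1,(h\alpha\gamma)^{-1}\eta]$. As $h\alpha=g$, we obtain
$$u[\gamma,\eta]=u[\alpha\gamma,\eta]\qquad\text{whenever $\gamma$ is closed.} \tag{3}$$

By connectedness, every line of $X'$ has the form $u[\gamma,\eta]$, with $\gamma$ not necessarily closed. Define
$$\varphi\bigl(u[\gamma,\eta]\bigr)=u[\alpha\gamma,\eta].$$
The equality $u[\gamma,\eta]=u[\gamma',\eta']$ holds exactly when the endpoints agree and $u[\gamma\gamma'^{-1},\eta\eta'^{-1}]=u$. By (3), this is equivalent to $u[\alpha\gamma,\eta]=u[\alpha\gamma',\eta']$. So $\varphi$ is a well-defined permutation of $X'$.

It maps $F_{jb}\cap X'$ onto $F_{\alpha j,b}\cap X'$, and it satisfies
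$$\varphi\bigl(v[(j,k),(b,c)]\bigr)=\varphi(v)[(\alpha j,\alpha k),(b,c)].$$
Hence it is an automorphism of the adjacency graph on $X'$. It permutes the maximal cliques, and so defines an element of $G$. By (3) it lies in $U_i$.

Finally, for $j\ne i$,
$$\varphi(\omega_j)=u[(i,\alpha j),(a,gj)]=u[(i,\alpha j),(a,h\alpha j)]=\omega'_{\alpha j}.$$
Thus $\varphi\omega=\omega'$. ∎

**Corollary 4.**

(a) *$G$ is generated by the groups $U_i$ and is sharply transitive on $\Omega'$.*

(b) *$U_i$ is sharply transitive on $u\cap\Omega$ for each $u\in X_i\cap X'$.*

(c) *$U_i$ fixes $i$ and is sharply transitive on $I\setminus\{i\}$. Also $\varphi U_i\varphi^{-1}=U_{\bar\varphi(i)}$ for all $\varphi\in G$.*

(d) *If $i,j,k$ are distinct, and $\varphi\in U_i$, $\psi\in U_j$, $\chi\in U_k$ satisfy $\varphi\psi\chi=1$, then $\varphi=\psi=\chi=1$.*

(e) *$|G|=|\Omega'|\ge s^3-s^2+s>\frac12(s^3-s)$.*

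*Proof.* (a), (b) The group generated by the $U_i$ is transitive on $\Omega'$, by Proposition 3 and connectedness. Suppose $\varphi\in G$ fixes $\omega$. Then $\bar\varphi=1$ by (2), so $\varphi$ fixes each $\omega_i$. A line has at most one neighbour in each $F_{jb}$, so $\varphi$ fixes every neighbour of a fixed line. Thus $\varphi=1$. This proves (a), and (b) follows from Proposition 3.

(c) Take $\omega\in\Omega'$ and $j\ne i$, and put $b=g_\omega(j)$. The lines $\omega_i$ and $M_b$ are disjoint, so collinearity gives a bijection from $\omega_i\cap\Omega$ to $M_b\setminus\{z_{ib}\}$. By (2), this bijection sends $\varphi\omega$ to $z_{\bar\varphi(j),b}$ for $\varphi\in U_i$. Sharp transitivity now follows from (b). The other assertions follow from the definitions.

(d) By (c), two of the three groups intersect trivially, so if one factor is trivial then all are. If none is trivial, then $\omega,\chi\omega,\psi\chi\omega$ form a triangle with sides in $X_k,X_j,X_i$. This is impossible.

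(e) A line $u\in X'$ has $s$ points in $\Omega'$. Each lies on $s$ other lines of $X'$, and each of those has $s-1$ further points in $\Omega'$. These $s+s^2(s-1)$ points are distinct because there are no triangles. ∎

## 3. Unitals: proof of Theorem A

Hermitian unitals satisfy (I) and (II) [16]. The only unital of order $2$ is the affine plane of order $3$, which is Hermitian. So let $\mathcal U$ be a unital of order $q\ge3$ satisfying (I) and (II). By Wilbrink's theorem it suffices to prove (III).

We use (I) in the following form.

**(O)** *Let $B,C$ be distinct blocks through $x$. Two distinct blocks that miss $x$ and meet both $B$ and $C$ have no common point outside $B\cup C$.*

In particular, distinct $x$-parallel blocks are disjoint, and the block provided by (II) is unique.

### 3.1. The quadrangle of a block

The quadrangle constructed here is Wilbrink's ([16]; see [4, §4]). We give full proofs to show that the parity of $q$ plays no role.

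Fix a block $B$, and let $\Omega$ be the set of points off $B$. For $i\in B$, let $X_i$ be the set of the $q^2-1$ other blocks through $i$.

For $i,j,k\in B$ with $j\notin\{i,k\}$ and $u\in X_i$, let $\sigma^j_k(u)\in X_k$ be the block through $k$ that is $j$-parallel to $u$. Then $\sigma^j_l\sigma^j_k=\sigma^j_l$, and $\sigma^j_i$ is the identity on $X_i$. So $\sigma_k^j:X_i\to X_k$ is a bijection.

For $u,u'\in X_i$, write $u\approx u'$ if $u=u'$ or if no block missing $i$ meets all of $B,u,u'$.

**Lemma 5.**

(a) *Let $j\in B\setminus\{i\}$. Distinct $u,u'\in X_i$ satisfy $u\approx u'$ if and only if no block of $X_j$ meets both. Consequently the maps $\sigma^j_k$ preserve $\approx$.*

(b) *Each $u\in X_i$ is related by $\approx$ to exactly $q-1$ blocks, including itself.*

(c) *For $k\ne i$ and $v\in X_k$, the $q-1$ blocks $\sigma^j_i(v)$, with $j\in B\setminus\{i,k\}$, are distinct and mutually related by $\approx$.*

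*Proof.* (a) If a block missing $i$ meets $B,u,u'$, then so does the block through $j$ that is $i$-parallel to it. The converse is clear. The last assertion holds because $u$ and $\sigma_k^j(u)$ meet the same blocks of $X_j$.

(b) The block $u$ meets $q$ blocks of $X_j$, and each of these meets $q-1$ further blocks of $X_i$. By (O), these $q(q-1)$ blocks are distinct. This leaves $q^2-1-q(q-1)=q-1$ blocks.

(c) Let $u=\sigma_i^j(v)$ and $u'=\sigma_i^{j'}(v)$ with $j\ne j'$. Suppose that $u=u'$ or $u\not\approx u'$. Then some $K\in X_j$ meets both $u$ and $u'$.

Since $u\parallel_jv$, the block $K$ meets $v$ in a point $w\notin B$. Since $u'\parallel_{j'}v$, the block $K'=j'w$ meets $u'$, and $w\notin u'$. Now $B$ and $u'$ miss $w$, and both meet the distinct blocks $K,K'$ through $w$. They intersect in $i\notin K\cup K'$, contradicting (O). ∎

Every $u\in X_i$ lies in a set of the kind described in (c). By (b), it follows that $\approx$ is an equivalence relation on $X_i$, with $q+1$ classes of size $q-1$.

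By (a) and (c), $\sigma^j_k$ induces a bijection from the classes of $X_i$ to those of $X_k$, and this bijection is independent of $j$. These bijections compose consistently, because $|B|\ge4$ lets us choose $j$ different from any three given points.

So we may label the classes of $X_i$ as $F_{ia}$, with $a$ in a set $A$ of size $q+1$, in such a way that $\sigma_k^j(F_{ia})=F_{ka}$. If $u\in F_{ia}$ and $v\in F_{ka}$ with $i\ne k$, then (c) shows that $u\parallel_jv$ for some $j$. In particular, such blocks $u$ and $v$ are disjoint.

Define a geometry $\mathcal S_B$ as follows. Its points are those of $\Omega$ together with new symbols $z_{ia}$, for $i\in B$ and $a\in A$. Its lines are
$$L_i=\{z_{ia}:a\in A\},\qquad M_a=\{z_{ia}:i\in B\},\qquad \hat u=(u\setminus\{i\})\cup\{z_{ia}\}\quad(u\in F_{ia}).$$

**Lemma 6.** *$\mathcal S_B$ is a generalized quadrangle of order $(q,q)$ in which every $L_j$ is regular.*

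*Proof.* There are $(q+1)(q^2+1)$ points. Every line has $q+1$ points, every point is on $q+1$ lines, and two lines share at most one point. We exclude triangles according to the number of new points among their vertices.

- With no new vertex, the three sides and $B$ would form an O'Nan configuration.
- With one new vertex $z_{ia}$, a block missing $i$ would meet $B$ and two blocks of $F_{ia}$.
- With two new vertices, a point of $\Omega$ would lie on two blocks of one $X_i$, or on blocks of both $F_{ia}$ and $F_{ka}$ with $i\ne k$.
- With three new vertices, the triangle would lie in the grid.

Each case is impossible. So for any line $\ell$, exactly $(q+1)q^2$ points off $\ell$ are collinear with a point of $\ell$, each with just one. These are all the points off $\ell$, so $\mathcal S_B$ is a generalized quadrangle.

The pairs $\{L_j,L_k\}$ are clearly regular. Any other line disjoint from $L_j$ is $\hat u$ for some $u\in F_{ia}$ with $i\ne j$. The transversals of $L_j$ and $\hat u$ are $M_a$ and the $q$ lines $\hat K$, where $K\in X_j$ meets $u$. All of them meet $L_j$ and the $q$ lines $\widehat{\sigma^j_k(u)}$, $k\ne j$. Hence $L_j$ is regular. ∎

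### 3.2. Translations

Fix a point $x$. For a block $B$ through $x$, apply Section 2 to $\mathcal S_B$, with $I=B$. Since $|\Omega|=q^3-q$, Corollary 4(e) shows that there is only one sheet.

The group $U_x$ therefore acts on both $\Omega$ and $B$, and so on all points of $\mathcal U$. Call this permutation group $T_B$. By the definition of $G$ and Corollary 4(b), (c), it has two properties.

- It fixes $x$, preserves every block $C$ through $x$, and is sharply transitive on $C\setminus\{x\}$.
- It maps every block $K$ meeting $B$ to a block. If $x\notin K$, the image is $x$-parallel to $K$, by the first property.

We must show that $T_B$ also maps the blocks *missing* $B$ to blocks. The argument follows the pattern of [10, Lemma 6.1].

There is at most one block through a given point that is $x$-parallel to a given block. This gives:

**(∗)** *Let $\varphi\in T_B$ and $\psi\in T_C$. Let $K$ be a block missing $x$ and meeting $B$ and $C$. If $\varphi$ and $\psi$ agree at one point of $K$, then they agree on $K$.*

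For $B\ne C$, call $\varphi\in T_B$ and $\psi\in T_C$ *matched* if they agree at some point of $(B\cup C)\setminus\{x\}$. Apply (∗) to the blocks joining that point to the other block, and then in the reverse direction. This shows that matched elements agree on all of $B\cup C$. Each $\varphi\in T_B$ is thus matched with exactly one element of $T_C$.

**Lemma 7.** *Let $B,C,D$ be distinct blocks through $x$. If $\varphi\in T_B$ is matched with $\psi\in T_C$ and with $\chi\in T_D$, then $\psi$ and $\chi$ are matched.*

*Proof.* Call a triple of distinct blocks through $x$ *good* if some block missing $x$ meets all three.

First suppose that $\{B,C,D\}$ is good, and let $K$ be such a block. By (∗), both $\psi$ and $\chi$ agree with $\varphi$ on $K$. So they agree with each other at $K\cap C$, and are matched.

In general, Lemma 5(b) shows that each pair of blocks through $x$ lies in exactly $q-2$ triples that are not good. Since $3+3(q-2)<q^2$, there is a fourth block $E$ through $x$ that forms a good triple with any two of $B,C,D$. Let $\rho\in T_E$ be matched with $\varphi$. By the first case, $\rho$ is matched with $\psi$ and with $\chi$. By the first case applied to $\{E,C,D\}$, the elements $\psi$ and $\chi$ are matched. ∎

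Now let $\varphi\in T_B$. Put $\varphi_B=\varphi$, and for each other block $C$ through $x$ let $\varphi_C\in T_C$ be matched with $\varphi$. By Lemma 7 these elements are pairwise matched. So on any block $D$ through $x$, both $\varphi_C$ and $\varphi$ agree with $\varphi_D$. Hence $\varphi=\varphi_C\in T_C$ for every $C$.

Every block meets some block $C$ through $x$, so $\varphi$ is an automorphism of $\mathcal U$. Thus $T_B$ is a group of $q$ *translations* with centre $x$, that is, automorphisms preserving every block through $x$.

Finally, assume the hypotheses of (III), and take $\varphi\in T_B$ with $\varphi y_1=z_1$. For $m=2,3$, the block $\varphi(y_1y_m)$ passes through $z_1$ and is $x$-parallel to $y_1y_m$. It therefore equals $z_1z_m$, so $\varphi y_m=z_m$. Hence $z_2z_3=\varphi(y_2y_3)\parallel_xy_2y_3$.

This proves (III), and with it Theorem A. ∎

One can also finish with the theorem of Grundhöfer, Stroppel and Van Maldeghem [3], which says that a unital of order $q$ with $q$ translations at every point is Hermitian.

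## 4. Quadrangles: proofs of Theorems B and C

We return to the setting of Section 2. Identifying a rank one group acting on a regulus is the strategy of [5, 14], where the group is given by hypothesis.

### 4.1. Results used

A *Moufang set* is a set $I$ with $|I|\ge3$ together with permutation groups $V_i$, $i\in I$, called root groups. Each $V_i$ fixes $i$ and is sharply transitive on $I\setminus\{i\}$, and $vV_iv^{-1}=V_{v(i)}$ for every $v$ in a root group.

Fix distinct $0,\infty\in I$. For $p\ne0,\infty$, define $x_p\in V_\infty$ and $y_p\in V_0$ by $x_p(0)=p=y_p(\infty)$. The Moufang set is *special* if
$$x_p^{-1}(0)=y_p^{-1}(\infty)\qquad\text{for all }p\neq0,\infty.$$
This is the usual condition $\tau(-p)=-\tau(p)$, where $-p=x_p^{-1}(0)$ and $\tau$ interchanges $0,\infty$ and conjugates $V_\infty$ to $V_0$.

- **(R1)** (De Medts and Segev [2]; Segev [8].) A finite special Moufang set is isomorphic to the projective line over some $\mathbb F_q$, with root groups induced by the transvection subgroups of $\mathrm{SL}_2(q)$.
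- **(R2)** (Steinberg [9, §6, Theorem 9].) The group $\mathrm{SL}_2(q)$ is presented by its elementary matrices $e_\pm(c)$, $c\in\mathbb F_q$, with relations
$$e_\pm(c)e_\pm(d)=e_\pm(c+d),\qquad w_\pm(\lambda)e_\pm(c)w_\pm(\lambda)^{-1}=e_\mp(-\lambda^{-2}c),$$
where $w_\pm(\lambda)=e_\pm(\lambda)e_\mp(-\lambda^{-1})e_\pm(\lambda)$ and $\lambda\ne0$.
- **(R3)** ([6, 1.2.3 and the dual of 2.2.1].) A thick quadrangle of order $(s,t)$ has $t\le s^2$. If it has a subquadrangle of order $(s,t')$ with $t'<t$, then $t\ge st'$.
- **(R4)** (J. A. Thas; see [6, 5.3.5].) Suppose that, in a quadrangle of order $(s,s^2)$ with $s>1$, any three pairwise disjoint lines with a common transversal lie in a proper subquadrangle of order $(s,t')$. Then the quadrangle is isomorphic to $Q(5,s)$.

### 4.2. The group of a sheet

By Corollary 4(c), each $U_i$ acts faithfully on $I$, and these groups make $I$ a Moufang set. We now omit the bars when elements of $G$ act on $I$.

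**Lemma 8.** *This Moufang set is special.*

*Proof.* We compute in $G$. Fix $p\neq0,\infty$, and put $x=x_p\in U_\infty$ and $y=y_p^{-1}\in U_0$. Let $y'\in U_0$ satisfy $y'(\infty)=x^{-1}(0)$. We must show that $y'=y$.

The element $\mu=yxy'$ interchanges $0$ and $\infty$. So $x_1=\mu y'\mu^{-1}$ and $x_2=\mu^{-1}y\mu$ lie in $U_\infty$. Direct substitution gives
$$x_1yx=\mu=xy'x_2.$$
Hence $y'=eyf$ for some $e,f\in U_\infty$, and therefore
$$(y'^{-1}y)\,(y^{-1}ey)\,f=1.$$
Since $y^{-1}(\infty)=p$, the three factors lie in $U_0$, $U_p$ and $U_\infty$. Corollary 4(d) gives $y'=y$. ∎

By (R1), $s=q$ is a prime power. We may identify $I$ with the projective line over $\mathbb F_q$, so that $U_i$ acts on $I$ as the group $V_i\le\mathrm{SL}_2(q)$ of transvections with centre $i$.

**Lemma 9.** *There is an isomorphism $\mathrm{SL}_2(q)\to G$ that respects the actions on $I$ and maps each $V_i$ onto $U_i$.*

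*Proof.* Send each elementary matrix to the element of $U_\infty$ or $U_0$ that acts in the same way on $I$. Consider the image in $G$ of a relation in (R2). By Corollary 4(c), its two sides lie in the same group $U_\infty$ or $U_0$. They act in the same way on $I$, so they are equal.

We obtain a homomorphism respecting the actions on $I$. By conjugation it maps every $V_i$ onto $U_i$, so it is surjective. Its kernel is trivial because $|G|>\frac12|\mathrm{SL}_2(q)|$, by Corollary 4(e). ∎

### 4.3. Proof of Theorem C

Fix a point $\omega$ of a sheet $(\Omega',X')$. Identify $A$ with $I$ using $g_\omega$, and identify $\mathrm{SL}_2(q)$ with $\Omega'$ by $\varphi\mapsto\varphi\omega$. By Corollary 4(b) and (2), the line of $X_i$ through $\varphi$ is
$$V_i\varphi\ \cup\ \{z_{i,\varphi^{-1}(i)}\}. \tag{4}$$

Realize $Q(4,q)$ as the quadric $\det Y=\lambda^2$ in the projective space of pairs $(Y,\lambda)\in M_2(\mathbb F_q)\oplus\mathbb F_q$. Its points with $\lambda=1$ are the elements of $\mathrm{SL}_2(q)$. Its section by $\lambda=0$ is the grid of rank one matrices up to scalars. Label by $z_{ia}$ the point with image $i$ and kernel $a$.

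We have $V_i=\{1+cN_i:c\in\mathbb F_q\}$, where $N_i$ has image and kernel $i$. So $V_i\varphi$ is an affine line on the quadric, and its point at infinity is $N_i\varphi$, which has label $z_{i,\varphi^{-1}(i)}$. Thus the sets (4) are exactly the $q+1$ lines of the quadric through $\varphi$.

It follows that each sheet, together with the grid, is a subquadrangle isomorphic to $Q(4,q)$. In particular $t\ge q$. If $t=q$, this subquadrangle is all of $\mathcal S$. Otherwise (R3) gives $t=q^2$. The sheets partition $X$, and each contains $q-1$ of the $q^2-1$ lines of $F_{ia}$. So there are $q+1$ sheets. ∎

### 4.4. Proof of Theorem B

Suppose that all lines are regular. By Theorem C we may assume that the order is $(q,q^2)$.

Let $L,L',L''$ be pairwise disjoint lines with a common transversal $M$. The grid spanned by $L$ and $L'$ contains $M$, so $L''$ meets this grid. By Theorem C, the three lines lie in a subquadrangle of order $(q,q)$, which is proper. By (R4), the quadrangle is $Q(5,q)$.

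The dual statement follows because $W(q)$ and $H(3,q^2)$ are the duals of $Q(4,q)$ and $Q(5,q)$. ∎
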